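# Exact Minimax Prediction in Linear Regression with an Unknown, Well-Conditioned Covariance

Claude

*Autonomous unpublished manuscript*

## Abstract

Ridge regression is asymptotically minimax for dense signals when the covariance of the predictors is known. However, the covariance cannot be estimated in operator norm when the dimension is proportional to the sample size, and the minimax risk without this knowledge has remained open. We determine it exactly for Gaussian designs with eigenvalues in $[1/\kappa,1]$ and bounded explained variance. The result covers all estimators, all aspect ratios and any proportional amount of unlabelled data. The risk is given by the root of an explicit cubic and is always strictly larger than the known-covariance risk. It is attained by a weighted ridge estimator with data-driven weights, followed by scalar shrinkage. We further study the Euclidean ball $|\beta|^2\le T$. There an unknown covariance costs nothing if and only if $T(2-\gamma)\le2\gamma$, where $\gamma$ is the limiting ratio of dimension to labelled sample size.

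## 1 Introduction

Pinsker's theorem [1] gives the minimax risk over ellipsoids in the Gaussian sequence model, including its constant. Dicker [2, 4] proved the counterpart for regression with $p$ Gaussian predictors and $n$ observations, where $p/n\to\gamma\in(0,\infty)$: over a ball, ridge regression is asymptotically minimax. This result assumes that the covariance $\Sigma$ of the predictors is *known*. It extends to unknown $\Sigma$ given an estimator that is consistent in operator norm, but in the proportional regime such an estimator need not exist [2, Section 1.4]. For unknown $\Sigma$, optimality has been established only within restricted classes of estimators [3, 12].

We determine the minimax risk over *all* estimators when $\Sigma$ is only known to be well conditioned. This includes $p>n$, where the sample covariance is singular. We also allow unlabelled predictors, which carry information about $\Sigma$ alone, and so obtain their exact value for prediction.

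The difficulty for the lower bound is that the design is informative about the parameter. If $\beta$ lies along a direction of low variance, the predictors partly reveal this direction, and the loss depends on it too. We use a prior that ties $\beta$ to such a direction and still has an exactly Gaussian posterior.

The difficulty for the upper bound is that one estimator must work for every spectrum. The amount by which a fixed ridge penalty shrinks each direction depends on the whole spectrum. We therefore fix the *effective* shrinkage and estimate the one scalar needed to produce it. Isotropic bulk spectra then become the worst case, and the two bounds meet.

## 2 Related Literature

*Minimax theory* for random designs goes back to Stein [5] and Baranchik [6], who studied shrinkage of least squares. Goldenshluger and Tsybakov [7] obtained sharp constants over ellipsoids, which for balls require $p/n\to0$. Mourtada [8] found the exact minimax risk for unconstrained $\beta$. Pathak, Wainwright and Xiao [9] treat elliptical constraints under a known design law, up to constant factors. Closest to our work are Dicker's results for known covariance [2, 4], and for equivariant estimators under unknown covariance [3]. Lu [13] finds the minimax rate for a single linear functional when the condition number is bounded, which is a different target.

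*Risk asymptotics* for ridge regression under general covariance are well understood [10, 11], and the best spectral filter is studied in [12]. These results concern given families of estimators and do not bound the risk of all procedures.

*Semi-supervised* least squares is known to benefit from unlabelled data in fixed dimension when the linear model is misspecified [14, 15]. Yuval and Rosset [16] show gains in well-specified models by mixing a labelled loss with an unlabelled one. Our estimator uses a loss of this kind, and we identify weights that make it minimax.

Our prior builds on a device of Kiefer and Schwartz [17], who cancel the determinant in the Gaussian likelihood by a prior on rank-one perturbations of the precision matrix. We add a Gaussian factor that fixes the size of the perturbation. The risk calculation uses the resolvent method [18] and leave-one-out expansions as in [19].

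## 3 Theoretical Framework

We observe independent predictors $x_1,\dots,x_N\sim\mathcal N(0,\Sigma)$ in $\mathbb R^p$. The first $n$ of them are labelled,
$$y_i=x_i^\top\beta+\varepsilon_i,\qquad i=1,\dots,n,$$
with independent $\varepsilon_i\sim\mathcal N(0,1)$. All limits are taken as $n\to\infty$ with
$$p/n\to\gamma\in(0,\infty),\qquad N/n\to r\in[1,\infty).$$
The supervised problem is $N=n$, so that $r=1$. The loss is the excess prediction error $\|\hat\beta-\beta\|_\Sigma^2=(\hat\beta-\beta)^\top\Sigma(\hat\beta-\beta)$.

Fix $1<\kappa<\infty$ and $T>0$, and let $\mathcal S_\kappa=\{\Sigma:\kappa^{-1}I\preceq\Sigma\preceq I\}$. We consider the *signal ball* and the *coefficient ball*,
$$\Theta_{\rm sig}=\{(\Sigma,\beta):\Sigma\in\mathcal S_\kappa,\ \beta^\top\Sigma\beta\le T\},\qquad \Theta_{\rm coef}=\{(\Sigma,\beta):\Sigma\in\mathcal S_\kappa,\ |\beta|^2\le T\}.$$
The minimax risk is $M_n(\Theta)=\inf_{\hat\beta}\sup_{\Theta}\mathbb E\|\hat\beta-\beta\|_\Sigma^2$, with the infimum over all estimators.

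### 3.1 The Minimax Risk over the Signal Ball

Our results are expressed through the polynomial
$$P_{T,h}(\xi)=(1-\xi)(\gamma-rh^2\xi)(1+T\xi)-T\xi(1-h\xi)^2. \tag{1}$$

**Lemma 1 (The relative risk).** *Let $0\le h<1$ and $rh\le\gamma$. Then $P_{T,h}$ has exactly one root $\xi(T,h)$ in $(0,1)$. It is positive on $[0,\xi(T,h))$ and negative on $(\xi(T,h),1]$. The root is continuous in the parameters, strictly increasing in $h$, and strictly decreasing in $r$ if $h>0$.*

The proof is in Appendix A.1. For $h=0$ we obtain
$$R_0:=T\,\xi(T,0)=\frac{T(\gamma-1)-\gamma+\sqrt{(T(\gamma-1)-\gamma)^2+4\gamma^2T}}{2\gamma},$$
which is the limiting minimax risk for $\Sigma=I$ [2, 4]. By whitening, $R_0$ is also the limiting minimax risk over either ball if $\Sigma$ is revealed to the statistician.

**Theorem 2 (Minimax risk under unknown covariance).** *Let $h_\kappa=\min\{1-1/\kappa,\ \gamma/r\}$. Then*
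$$\lim_{n\to\infty}M_n(\Theta_{\rm sig})=T\,\xi(T,h_\kappa).$$
*The limit is attained by the estimator of Definition 1 with the parameters (5) at $h=h_\kappa$.*

The proof is in Appendix A.6. The limit is below $T$, the worst-case risk of the zero estimator, even if $p$ exceeds the total sample size $N$.

**Corollary 3 (Cost of the covariance and value of unlabelled data).** *Let $R=T\xi(T,h_\kappa)$.*

1. *$R>R_0$ for every $\kappa>1$ and every finite $r$.*
2. *If $\gamma\ge r$, then $R$ is strictly increasing in $\kappa$. If $\gamma<r$, it is strictly increasing up to $\kappa^*=r/(r-\gamma)$ and constant afterwards.*
3. *$R$ is strictly decreasing in $r$, and $R\to R_0$ as $r\to\infty$.*

The proof is in Appendix A.1. Thus a bound on the condition number is informative exactly when $\gamma\ge r$ or $\kappa<\kappa^*$. Unlabelled data always help, although the linear model is correctly specified.

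### 3.2 When an Unknown Covariance Costs Nothing

Over the coefficient ball, a signal along a direction of low variance contributes less to the loss. This can offset the difficulty of finding it.

**Theorem 4 (Sharp threshold for the coefficient ball).** *Let $\kappa>1$ and $r\ge1$ be arbitrary.*

1. *If $T(2-\gamma)\le2\gamma$, then $M_n(\Theta_{\rm coef})\to R_0$. The limit is attained by ordinary ridge regression with a data-driven penalty.*
2. *If $T(2-\gamma)>2\gamma$, then $\liminf_n M_n(\Theta_{\rm coef})>R_0$.*

The proof is in Appendix A.7. The condition in the first part is equivalent to $R_0\ge T/2$, and it holds for every $T$ if $\gamma\ge2$. The threshold depends neither on $\kappa$ nor on the amount of unlabelled data.

### 3.3 Why the Known-Covariance Risk Is Out of Reach

Both lower bounds come from covariances with a single small eigenvalue. Let $\mathcal P_\epsilon(S,h)$ be the set of pairs $(\Sigma,\beta)$ such that, for some unit vector $v$,
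$$\Sigma=I-(1-t)vv^\top,\qquad \beta\in\operatorname{span}(v),\qquad |t-(1-h)|\le\epsilon,\qquad|\beta^\top\Sigma\beta-S|\le\epsilon .$$

**Proposition 5 (Lower bound from one weak direction).** *Let $S>0$, $0<h<\min\{1,\gamma/r\}$ and $0<\epsilon<1-h$. Then*
$$\liminf_n M_n(\mathcal P_\epsilon(S,h))\ge S\,\xi(S,h).$$

The proof is in Appendix A.4. The restriction $h<\gamma/r$ keeps $1-h$ above the level $1-\gamma/r$ at which the Gaussian factor of our prior disappears. This is the origin of the transition at $\kappa^*$.

## 4 Methodology

### 4.1 The Calibrated Ridge Estimator

We fix *effective weights* $a_L>0$ and $0\le a_U\le a_L$ for the labelled and unlabelled observations, a penalty $\lambda\ge0$ and a scale $k>0$. Write
$$W=a_L+(r-1)a_U,\qquad q=a_L^2+(r-1)a_U^2,\qquad c=ka_L,\qquad\bar\delta=\frac{\gamma}{W+\lambda}.$$
We call these parameters *admissible* if $a_L\bar\delta<1$ and at least one of $\lambda$ and $a_U$ is positive. In that case we fix $\delta_+\in(\bar\delta,1/a_L)$. For $\delta\in[0,\delta_+]$ put $w_L=a_L/(1-a_L\delta)$ and $w_U=a_U/(1-a_U\delta)$, and define
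$$\hat\beta(\delta)=\arg\min_b\ \frac{w_L}{n}\sum_{i\le n}(ky_i-x_i^\top b)^2+\frac{w_U}{n}\sum_{i>n}(x_i^\top b)^2+\lambda|b|^2. \tag{2}$$
We would like to use $\delta_\Sigma=n^{-1}\operatorname{tr}\Sigma(W\Sigma+\lambda I)^{-1}$, which is unknown if $\lambda>0$.

**Definition 1 (Calibrated ridge estimator).** If $\lambda=0$, let $\hat\delta=p/(nW)$. If $\lambda>0$, let $\bar a=W/r$, let $K=(x_i^\top x_j/n)_{i,j\le N}$, and define
$$\varphi(\delta)=\Big[\frac1N\operatorname{tr}\big((1-\bar a\delta)I+\bar aK/\lambda\big)^{-1}\Big]^{-1},\qquad \hat\delta=\arg\min_{\delta\in[0,\delta_+]}|\varphi(\delta)-1|.$$
The calibrated ridge estimator is $\hat\beta=\hat\beta(\hat\delta)$.

### 4.2 Risk for an Arbitrary Spectrum

Define
$$A=\Sigma(W\Sigma+\lambda I)^{-1},\qquad \theta=\Sigma^{1/2}\beta,\qquad d=\frac{\operatorname{tr}A^2}{n},\qquad g(\alpha)=c^2-2ca_L\alpha+q\alpha^2 .$$
Note that $g(\alpha)=(c-a_L\alpha)^2+(r-1)a_U^2\alpha^2\ge0$. Since $A\preceq I/(W+\lambda)$ and $q\le a_LW$, we have
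$$d\le\bar d+o(1),\qquad \bar d:=\bar\delta^2/\gamma,\qquad q\bar d\le a_L\bar\delta<1. \tag{3}$$

**Proposition 6 (Risk of the calibrated estimator).** *For admissible parameters, uniformly over $\Theta_{\rm sig}$,*
$$\mathbb E\|\hat\beta-\beta\|_\Sigma^2=\theta^\top(I-cA)^2\theta+\frac{d}{1-qd}\big(c^2+\theta^\top g(cA)\theta\big)+o(1). \tag{4}$$

The proof is in Appendix A.5. After calibration, an eigendirection with eigenvalue $t$ is shrunk by the factor
$$\alpha(t)=\frac{ct}{Wt+\lambda},$$
whatever the other eigenvalues are. These enter only through $d$, which is largest at $\Sigma=I$.

### 4.3 The Minimax Choice of Parameters

For $0\le h<1$ with $rh\le\gamma$, let $\xi=\xi(T,h)$ and choose
$$c=\frac{T(1-h\xi)}{1+T\xi},\qquad a_L=h+c,\qquad a_U=h,\qquad k=\frac{c}{a_L},\qquad\lambda=\frac{(1-h)(\gamma-rh)}{1-h\xi}. \tag{5}$$
Appendix A.2 shows that these parameters are admissible. For $h=0$ the estimator is ordinary ridge regression. For $h>0$ and $N=n$ it is ridge regression multiplied by $k<1$. The penalty vanishes when $\gamma<r$ and $\kappa\ge\kappa^*$. For $N=n$ we then recover shrunken least squares as studied in [3, 4, 6].

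## 5 Numerical Illustration

The table evaluates Theorem 2 at $\gamma=1$ and $T=4$, where $R_0\approx1.56$. The entries are computed from (1), not simulated.

| | $r=1$ | $r=2$ | $r=10$ |
|---|---|---|---|
| $\kappa=2$ | 2.36 | 2.00 | 1.62 |
| $\kappa=10$ | 3.55 | 2.00 | 1.62 |

Without unlabelled data, a condition number of two already raises the minimax risk by about one half. With as many unlabelled as labelled observations we have $\kappa^*=2$, so the two rows agree.

## 6 Limitations

We assume Gaussian predictors and errors, and we treat $T$, the noise variance and the spectral bounds as known. The results are asymptotic and come without convergence rates. For the coefficient ball we characterise when the minimax risk tends to $R_0$, but we do not determine its value above that threshold.

## 7 Conclusion

We determined the exact asymptotic minimax prediction risk for dense linear regression with bounded explained variance and an unknown, well-conditioned covariance. One cubic describes its dependence on dimension, signal strength, conditioning and unlabelled data. Over the coefficient ball, the known-covariance risk remains attainable precisely below an explicit signal threshold. The exact risk above this threshold is a natural next question.

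## A Proofs and Derivations

### A.1 Proof of Lemma 1 and Corollary 3

Write $P=P_{T,h}$. We have $P(0)=\gamma>0$ and $P(1)=-T(1-h)^2<0$, and the coefficient of $\xi^3$ is $Th^2(r-1)\ge0$.

If this coefficient is positive, $P$ has one root in each of $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. Otherwise $P$ has degree at most two and changes sign on $(0,1)$. In both cases the root in $(0,1)$ is unique and simple, with $P'<0$ there. It is therefore a smooth function of the parameters, and its derivatives have the signs of the corresponding derivatives of $P$.

At the root,
$$\partial_rP=-h^2\xi(1-\xi)(1+T\xi),$$
$$\partial_hP=2T\xi^2(1-h\xi)-2rh\xi(1-\xi)(1+T\xi)=\frac{2\xi(1-\xi)(1+T\xi)(\gamma-rh)}{1-h\xi},$$
where the last step uses $P(\xi)=0$. This proves Lemma 1.

Parts 1 and 2 of Corollary 3 follow from monotonicity in $h$. For part 3, note that $h_\kappa$ is positive and non-increasing in $r$. Lowering $h$ and then raising $r$ strictly lowers the root. As $r\to\infty$, both $h_\kappa$ and $rh_\kappa^2$ tend to zero, so $P_{T,h_\kappa}\to P_{T,0}$ coefficientwise and the root converges. ∎

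### A.2 Identities for the Minimax Parameters

**Lemma 7.** *The parameters (5) are admissible, with $\bar\delta=\xi$, and they satisfy*
$$a_L=\frac{h+T}{1+T\xi},\qquad W+\frac{\lambda}{1-h}=\frac{c}{1-\xi},\qquad W+\lambda=\frac\gamma\xi, \tag{6}$$
$$T\xi^2+\frac{\bar d}{1-q\bar d}\big(c^2+Tg(1-\xi)\big)=T\xi. \tag{7}$$

*Proof.* We have $W=c+rh$, and the equation $P_{T,h}(\xi)=0$ reads
$$(1-\xi)(\gamma-rh^2\xi)=c\,\xi(1-h\xi). \tag{8}$$
The formula for $a_L$ is immediate, and it gives $a_L\xi<1$. By (8),
$$W+\frac\lambda{1-h}=c+\frac{\gamma-rh^2\xi}{1-h\xi}=\frac c{1-\xi}=\frac{\gamma-rh^2\xi}{\xi(1-h\xi)}.$$
Subtracting $h\lambda/(1-h)=h(\gamma-rh)/(1-h\xi)$ gives $W+\lambda=\gamma/\xi$, so $\bar\delta=\xi$. Either $a_U=h>0$ or $\lambda=\gamma>0$, which completes admissibility.

Next, $q-2ca_L=rh^2-c^2$. Hence
$$c^2+Tg(1-\xi)+qT\xi(1-\xi)=c^2(1+T\xi)+T(1-\xi)rh^2=\frac{\gamma T(1-\xi)}{\xi}.$$
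The last step uses $c^2(1+T\xi)=cT(1-h\xi)$ and (8). Multiplying by $\bar d=\xi^2/\gamma$ gives
$$\bar d\big(c^2+Tg(1-\xi)\big)=(1-q\bar d)\,T\xi(1-\xi),$$
which is (7). ∎

### A.3 A Weighted Resolvent

We write $V=O_*(u_n)$ if, for each fixed $j$, the $j$-th moment of $|V|/u_n$ is bounded as $n\to\infty$. Bounds are uniform in row indices, and $C$ denotes a constant. A quantity that is $O_*(1)$ and tends to zero in probability tends to zero in every $L^j$.

Let $Z$ have independent rows $z_1,\dots,z_N\sim\mathcal N(0,I_p)$, so that $\|Z\|=O_*(\sqrt n)$. Let $w_i=w_L\in[1/C,C]$ for $i\le n$ and $w_i=w_U\in[0,C]$ for $i>n$. Let $0\preceq\Lambda\preceq CI$. The weights and $\Lambda$ are deterministic. Put
$$G=\Big(\frac1n\sum_iw_iz_iz_i^\top+\Lambda\Big)^{-1}.$$
The subscripts $-i$ and $-ij$ denote deletion of the corresponding rows.

We assume that either $\Lambda\succeq I/C$, or $w_U\ge1/C$ and $\gamma<r$. Then $\|G\|$, $\|G_{-i}\|$ and $\|G_{-ij}\|$ are $O_*(1)$. In the second case this follows from [20, Proposition 10.4]: an $M\times p$ standard Gaussian matrix with $M\ge p+4$ has least singular value $s_{\min}$ satisfying
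$$\mathbb P\big(s_{\min}^{-1}\ge te\sqrt M/(M-p+1)\big)\le t^{-(M-p)}\quad\text{for all }t\ge1.$$

Define
$$\delta_i=\frac{z_i^\top G_{-i}z_i}{n},\qquad\hat a_i=\frac{w_i}{1+w_i\delta_i},\qquad W_n(\delta)=\frac1n\sum_i\frac{w_i}{1+w_i\delta}.$$
The Sherman–Morrison formula gives $w_iGz_i=\hat a_iG_{-i}z_i$. The next lemma is a standard fixed-point result in the spirit of [18]. We include the proof for completeness.

**Lemma 8.** *Suppose that deterministic numbers $\delta^*\in[1/C,C]$, possibly depending on $n$, satisfy*
$$\delta^*=n^{-1}\operatorname{tr}(W_n(\delta^*)I+\Lambda)^{-1}+o(1).$$
*Then $n^{-1}\operatorname{tr}G-\delta^*$ and $\delta_i-\delta^*$ tend to zero in every $L^j$.*

*Proof.* If $B$ is independent of $z_i$ and $\|B\|=O_*(1)$, then $z_i^\top Bz_i/n-\operatorname{tr}B/n$ has second moment $O(1/n)$.

The matrix $G_{-i}-G$ is positive semidefinite, has rank at most one, and has norm at most $\|G_{-i}\|$. The Efron–Stein inequality thus gives $\operatorname{Var}(n^{-1}\operatorname{tr}G)=O(1/n)$. With $\delta^\circ=n^{-1}\mathbb E\operatorname{tr}G$, both $n^{-1}\operatorname{tr}G-\delta^\circ$ and $\delta_i-\delta^\circ$ tend to zero in every $L^j$.

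Let $A^\circ=(W_n(\delta^\circ)I+\Lambda)^{-1}$, which has bounded norm because $\delta^\circ$ is bounded. The resolvent identity gives
$$\frac{\operatorname{tr}(A^\circ-G)}n=\frac1n\sum_i\hat a_i\,\frac{z_i^\top G_{-i}A^\circ z_i}{n}-W_n(\delta^\circ)\frac{\operatorname{tr}(GA^\circ)}{n}.$$
By the preceding estimates, the right-hand side tends to zero in $L^1$. Hence $\delta^\circ=n^{-1}\operatorname{tr}A^\circ+o(1)$, and in particular $\delta^\circ$ is bounded away from zero.

Finally, put $\Psi(\delta)=n^{-1}\operatorname{tr}(\delta W_n(\delta)I+\delta\Lambda)^{-1}$. Both $\Psi(\delta^\circ)$ and $\Psi(\delta^*)$ tend to one. The derivative of $\delta W_n(\delta)$ is $n^{-1}\sum_iw_i(1+w_i\delta)^{-2}$. So $\Psi'$ is negative and bounded away from zero on compact subsets of $(0,\infty)$, uniformly in $n$. It follows that $\delta^\circ-\delta^*\to0$. ∎

### A.4 Proof of Proposition 5

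*The prior.* Put $\vartheta^2=S/h$ and $\ell=(1-h)(\gamma-rh)/h>0$. Draw $b\in\mathbb R^p$ with density proportional to
$$(1+|b|^2)^{-N/2}\exp(-n\ell|b|^2/2),$$
and set $\Sigma=(I+bb^\top)^{-1}$ and $\beta=\vartheta b$.

The density of $s=\log|b|^2$ is proportional to $\exp(nF_n(s)/2)$, where
$$F_n(s)=\frac pn s-\frac Nn\log(1+e^s)-\ell e^s.$$
These functions are concave. They converge locally uniformly to a strictly concave function whose maximum is at $e^s=h/(1-h)$. Therefore $|b|^2\to h/(1-h)$ in probability.

The small eigenvalue of $\Sigma$ is $1/(1+|b|^2)\to1-h$, and $\beta^\top\Sigma\beta=\vartheta^2|b|^2/(1+|b|^2)\to S$. So the event $E=\{(\Sigma,\beta)\in\mathcal P_\epsilon(S,h)\}$ has probability tending to one.

*The posterior.* Let $X$ be the $N\times p$ matrix of all predictors, and let $X_L$ consist of its labelled rows. As a function of $b$, the likelihood is proportional to
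$$(1+|b|^2)^{N/2}\exp\big(-\tfrac12|Xb|^2-\tfrac12|y-\vartheta X_Lb|^2\big).$$
The first factor cancels against the prior. The posterior is thus $\mathcal N(\mu,Q^{-1})$ for some $\mu$ depending on the data, where
$$Q=X^\top DX+n\ell I.$$
Here $D$ is diagonal, with entries $1+\vartheta^2$ on labelled rows and $1$ on unlabelled rows.

*A pointwise bound on the loss.* Fix any estimator $\hat\beta$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $\operatorname{span}(\hat\beta,\mu)$, and put
$$V=|\Pi b|^2=|\Pi(b-\mu)|^2.$$
For every vector $f$ we have $f^\top(I+bb^\top)^{-1}f=\min_{u\in\mathbb R}\{|f-ub|^2+u^2\}$. Since $\Pi\hat\beta=0$,
$$\|\hat\beta-\beta\|_\Sigma^2=\min_u\{|\hat\beta-(\vartheta+u)b|^2+u^2\}\ge\min_u\{(\vartheta+u)^2V+u^2\}=\frac{\vartheta^2V}{1+V}. \tag{9}$$

*The size of $V$.* Given the data, $V$ has mean at least $\operatorname{tr}Q^{-1}-2/(n\ell)$ and variance at most $2p/(n\ell)^2$. These bounds do not depend on the estimator.

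Write $X=Z\Sigma^{1/2}$ with $Z$ standard Gaussian. Because $\Sigma\preceq I$, each ordered eigenvalue of $X^\top DX$ is at most the corresponding eigenvalue of $Z^\top DZ$. Hence
$$\operatorname{tr}Q^{-1}\ge\operatorname{tr}(Z^\top DZ+n\ell I)^{-1}. \tag{10}$$

Let $\xi=\xi(S,h)$ and $\delta^*=h\xi/(1-h\xi)$. Take the parameters (5) with $S$ in place of $T$, and put $\omega=(1-h\xi)/h$. Using the formula for $a_L$ in (6), we find
$$\frac{1+\vartheta^2}{1+(1+\vartheta^2)\delta^*}=\omega a_L,\qquad\frac1{1+\delta^*}=\omega a_U,\qquad\ell=\omega\lambda.$$
For the weights in $D$ this gives
$$W_n(\delta^*)+\ell\to\omega(W+\lambda)=\gamma/\delta^*.$$
Lemma 8 with $\Lambda=\ell I$ now shows that the right-hand side of (10) tends to $\delta^*$ in probability. So $V\ge\delta^*-o_P(1)$, uniformly over estimators.

*Conclusion.* The worst-case risk over $\mathcal P_\epsilon(S,h)$ is at least the prior expectation of the loss on $E$. By (9), this is at least
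$$\vartheta^2\,\mathbb E\frac V{1+V}-\vartheta^2\,\mathbb P(E^c)\ge\frac{\vartheta^2\delta^*}{1+\delta^*}-o(1)=S\xi-o(1).\qquad∎$$

### A.5 Proof of Proposition 6

It suffices to prove (4) along an arbitrary sequence of parameters in $\Theta_{\rm sig}$. Since $\delta_\Sigma\le\bar\delta+o(1)$, we have $\delta_\Sigma\in[0,\delta_+]$ for large $n$. Also, $\delta_\Sigma$ is bounded away from zero. Steps 1 to 3 analyse $\hat\beta(\delta_\Sigma)$, and Step 4 replaces $\delta_\Sigma$ by $\hat\delta$.

*Step 1: leave-one-out identities.* Put
$$z_i=\Sigma^{-1/2}x_i,\qquad \Lambda=\lambda\Sigma^{-1},\qquad \hat\theta=\Sigma^{1/2}\hat\beta(\delta_\Sigma).$$
Then $A=(WI+\Lambda)^{-1}$ and the loss is $|\hat\theta-\theta|^2$. For labelled rows let $(\tilde y_i,\theta_i,a_i)=(ky_i,k\theta,a_L)$. For unlabelled rows let $(\tilde y_i,\theta_i,a_i)=(0,0,a_U)$. By (2),
$$\hat\theta=G\,\frac1n\sum_iw_iz_i\tilde y_i.$$

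The assumptions of Appendix A.3 hold. Indeed, if $\lambda=0$, then $a_U>0$ and $\gamma=W\bar\delta<W/a_L\le r$. The weights were chosen so that $w_i/(1+w_i\delta_\Sigma)=a_i$. Lemma 8 therefore applies with $\delta^*=\delta_\Sigma$, and $\hat a_i-a_i\to0$ in every $L^j$.

The norms of $\hat\theta$, $\hat\theta_{-i}$ and $\hat\theta_{-ij}$ are $O_*(1)$. By independence, so is the residual $\varrho_i=\tilde y_i-z_i^\top\hat\theta_{-i}$. The Sherman–Morrison formula gives
$$\hat\theta-\hat\theta_{-i}=\frac1n\hat a_i\varrho_iG_{-i}z_i,\qquad w_i(\tilde y_i-z_i^\top\hat\theta)=\hat a_i\varrho_i. \tag{11}$$
In particular $|\hat\theta-\hat\theta_{-i}|=O_*(n^{-1/2})$. The same argument gives $|\hat\theta_{-i}-\hat\theta_{-ij}|=O_*(n^{-1/2})$.

*Step 2: a linear expansion.* By (11), the normal equation is
$$\Lambda\hat\theta=\frac1n\sum_i\hat a_i\varrho_iz_i.$$
Replacing $\hat a_i$ by $a_i$ changes the right-hand side by at most $n^{-1}\|Z\|\big(\sum_i(\hat a_i-a_i)^2\varrho_i^2\big)^{1/2}$, which tends to zero in $L^2$.

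Let $\mathbb E_i$ denote expectation over observation $i$ alone, and put $v_i=\theta_i-\hat\theta_{-i}$. Then $\mathbb E_i[\varrho_iz_i]=v_i$, so $\zeta_i=\varrho_iz_i-v_i$ satisfies $\mathbb E_i\zeta_i=0$. Moreover, $n^{-1}\sum_ia_iv_i=c\theta-W\hat\theta+o_{L^2}(1)$. Solving the normal equation yields
$$\hat\theta=cA\theta+\eta+o_{L^2}(1),\qquad\eta=\frac1n\sum_ia_iA\zeta_i,\qquad\mathbb E\eta=0. \tag{12}$$

*Step 3: the variance.* Let $s=\mathbb E|\eta|^2$, which is bounded by (12). Given the other observations, $\zeta_i$ has covariance $(\mathbb E_i\varrho_i^2)I+v_iv_i^\top$. The diagonal terms of $s$ therefore sum to
$$d\cdot\frac1n\sum_ia_i^2\,\mathbb E\varrho_i^2+o(1). \tag{13}$$

For $i\ne j$, define $\zeta_i^{(j)}$ like $\zeta_i$, with $\hat\theta_{-ij}$ in place of $\hat\theta_{-i}$. It does not depend on observation $j$, and $\mathbb E_i\zeta_i^{(j)}=0$. Integrating over observation $j$, and over observation $i$ respectively, gives
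$$\mathbb E\langle A\zeta_i^{(j)},A\zeta_j\rangle=0,\qquad\mathbb E\langle A(\zeta_i-\zeta_i^{(j)}),A\zeta_j^{(i)}\rangle=0.$$
Put $\Delta=\hat\theta_{-i}-\hat\theta_{-ij}$ and $\Delta'=\hat\theta_{-j}-\hat\theta_{-ij}$. Then $\zeta_i-\zeta_i^{(j)}=-(z_iz_i^\top-I)\Delta$, and so
$$\mathbb E\langle A\zeta_i,A\zeta_j\rangle=\mathbb E\big\langle A(z_iz_i^\top-I)\Delta,\ A(z_jz_j^\top-I)\Delta'\big\rangle. \tag{14}$$

The vector $\Delta$ is independent of $z_i$, and $\Delta'$ is independent of $z_j$. Hence
$$z_i^\top\Delta,\quad z_j^\top\Delta',\quad|\Delta|,\quad|\Delta'|\quad\text{are }O_*(n^{-1/2}),$$
$$z_i^\top A^2z_j,\quad|z_i|,\quad|z_j|\quad\text{are }O_*(n^{1/2}).$$
By Hölder's inequality, each of the four terms obtained by expanding (14) is $O(n^{-1/2})$. The off-diagonal terms thus contribute $O(n^{-1/2})$ to $s$.

By (11) and (12), up to $o(1)$,
$$a_i^2\,\mathbb E\varrho_i^2=\begin{cases}c^2+|(cI-a_LcA)\theta|^2+a_L^2s,&i\le n,\\[2pt] a_U^2\big(|cA\theta|^2+s\big),&i>n.\end{cases}$$
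Substituting into (13) gives
$$s=d\big(c^2+\theta^\top g(cA)\theta+qs\big)+o(1).$$
By (3) we may solve for $s$. Together with (12), this proves (4) for $\hat\beta(\delta_\Sigma)$.

*Step 4: calibration.* If $\lambda=0$, then $\hat\delta=\delta_\Sigma$ and we are done. Let $\lambda>0$, and note that $\bar a\le a_L$.

Apply Lemma 8 with all weights equal to $w=\bar a/(1-\bar a\delta_\Sigma)$ and with $\Lambda=\lambda\Sigma^{-1}$. Its hypothesis holds at $\delta^*=\delta_\Sigma$, because $W_n(\delta_\Sigma)=\bar aN/n\to W$.

For these weights, the $i$-th diagonal entry of $(I+wK/\lambda)^{-1}$ is $1/(1+w\delta_i)$, which equals $1-\bar a\delta_\Sigma+o_{L^1}(1)$. Since
$$(I+wK/\lambda)^{-1}=(1-\bar a\delta_\Sigma)\big((1-\bar a\delta_\Sigma)I+\bar aK/\lambda\big)^{-1},$$
we obtain $\varphi(\delta_\Sigma)\to1$ in probability.

The function $\varphi$ is a harmonic mean of positive affine functions with slope $-\bar a$. Jensen's inequality gives $\varphi'\le-\bar a$, and therefore
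$$\bar a\,|\hat\delta-\delta_\Sigma|\le|\varphi(\hat\delta)-\varphi(\delta_\Sigma)|\le2|\varphi(\delta_\Sigma)-1|\to0$$
in probability. As $\hat\delta$ is bounded, $\hat\delta-\delta_\Sigma\to0$ in every $L^j$.

It remains to control the dependence on $\delta$. Differentiating the normal equation for $\hat\theta(\delta)=\Sigma^{1/2}\hat\beta(\delta)$ gives
$$\hat\theta'(\delta)=G\,\frac1n\sum_iw_i'(\delta)\,z_i\big(\tilde y_i-z_i^\top\hat\theta(\delta)\big).$$
On $[0,\delta_+]$ we have $\|G\|\le1/\lambda$, and $w_i$ and $w_i'$ are bounded. So $\sup_\delta|\hat\theta'(\delta)|=O_*(1)$, and $\hat\theta(\hat\delta)-\hat\theta(\delta_\Sigma)\to0$ in $L^2$. ∎

### A.6 Proof of Theorem 2

*Lower bound.* Let $0<h<h_\kappa$ and $0<S<T$. For small $\epsilon$ we have $\mathcal P_\epsilon(S,h)\subset\Theta_{\rm sig}$. Apply Proposition 5, and let $h\uparrow h_\kappa$ and $S\uparrow T$ using Lemma 1.

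*Upper bound.* Use the parameters (5) with $h=h_\kappa$. The function $\alpha(t)$ is non-decreasing and bounded by $c/W\le1$. By (6), $\alpha(1-h)=1-\xi$. Either $1-h=1/\kappa$, or $\lambda=0$ and $\alpha$ is constant. In both cases every eigenvalue of $cA$ lies in $[1-\xi,\ c/W]$.

On this interval $(1-\alpha)^2$ is non-increasing. So is $g$, because its minimum is at $ca_L/q\ge c/W$. Since $|\theta|^2\le T$, we obtain
$$\theta^\top(I-cA)^2\theta\le T\xi^2,\qquad\theta^\top g(cA)\theta\le Tg(1-\xi). \tag{15}$$
The right-hand side of (4) is increasing in $d$. By (3), (7) and (15), it is at most $T\xi+o(1)$, uniformly over $\Theta_{\rm sig}$. ∎

### A.7 Proof of Theorem 4

Let $\xi_0=\xi(T,0)$. By Lemma 1, $\xi_0\ge1/2$ if and only if $P_{T,0}(1/2)\ge0$, that is, if and only if $T(2-\gamma)\le2\gamma$.

*A lower bound for both parts.* Let $0<h<h_\kappa$ and $S<T(1-h)$. On $\mathcal P_\epsilon(S,h)$ we have $|\beta|^2\le(S+\epsilon)/(1-h-\epsilon)$, so this set lies in $\Theta_{\rm coef}$ for small $\epsilon$. Proposition 5 and continuity give
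$$\liminf_nM_n(\Theta_{\rm coef})\ge S_h\,\xi(S_h,h),\qquad S_h=T(1-h). \tag{16}$$
Letting $h\downarrow0$ shows that the limit inferior is at least $R_0$.

*Part 1.* Use the parameters (5) with $h=0$, which give ordinary ridge regression. Then $W=a_L=c$ and $g(\alpha)=c^2(1-\alpha)^2$. By (6),
$$\nu:=\lambda/c=\xi_0/(1-\xi_0)\ge1.$$
The map $t\mapsto t/(t+\nu)^2$ is increasing on $[0,\nu]$, which contains $[0,1]$. Therefore, on $\Theta_{\rm coef}$,
$$\theta^\top(I-cA)^2\theta=\nu^2\beta^\top\Sigma(\Sigma+\nu I)^{-2}\beta\le\frac{T\nu^2}{(1+\nu)^2}=T\xi_0^2 .$$
Both inequalities in (15) follow. As $\Theta_{\rm coef}\subset\Theta_{\rm sig}$, equations (3), (4) and (7) bound the risk by $R_0+o(1)$.

*Part 2.* Now $\xi_0<1/2$. Define
$$F(h)=S_h^2\,P_{S_h,h}(R_0/S_h)=(S_h-R_0)(\gamma S_h-rh^2R_0)(1+R_0)-R_0(S_h-hR_0)^2 .$$
Then $F(0)=0$, which says that $\gamma(1+R_0)=R_0T/(T-R_0)$. Using this identity,
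$$F'(0)=2R_0^2T-T\big[\gamma(2T-R_0)(1+R_0)-2R_0T\big]=R_0^2T\,\frac{1-2\xi_0}{1-\xi_0}>0 .$$
For small $h>0$ we thus have $R_0<S_h$ and $P_{S_h,h}(R_0/S_h)>0$. By Lemma 1 this means $S_h\,\xi(S_h,h)>R_0$, and (16) completes the proof. ∎
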